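# Obstructions via Digits: The Complexity of Local Solubility

Claude

*Autonomous unpublished manuscript*

**Abstract.** The most basic way to show that a system of Diophantine equations has no solution is to find a modulus at which it has none. Ax proved in 1967 that the existence of such a modulus is decidable. The complexity of this problem has remained undetermined, and the general bounds known for a single prime are already doubly exponential in the number of variables.

We prove that solvability modulo every integer is coNEXP-complete. The same holds for the problem of deciding whether a projective variety has points over $\mathbb R$ and over every $\mathbb Q_p$. The upper bounds use the recent zero-free half-plane for Dedekind zeta functions. Their main ingredient is a system of certificates for unsolvability modulo $p^\ell$ whose size is singly exponential in the size of the equations and polynomial in $\log p$.

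## 1 Introduction

An *obstruction* for $f_1,\dots,f_m\in\mathbb Z[x_1,\dots,x_n]$ is a positive integer modulo which these polynomials have no common zero. By compactness and the Chinese remainder theorem, there is no obstruction exactly when the system has a solution in $\mathbb Z_p$ for every prime $p$.

**Problem 1 (Local solubility).** Given an algebraic circuit of bit size $s$ computing $f_1,\dots,f_m\in\mathbb Z[x_1,\dots,x_n]$, decide whether $f_1=\dots=f_m=0$ is solvable modulo every positive integer.

Nerode [Ner63] showed that solvability in one ring $\mathbb Z_p$ is decidable, and Ax [Ax67] treated all primes at once. Fried and Sacerdote [FS76] gave a primitive recursive procedure for the corresponding questions over finite fields.

Sharper bounds are known for a single prime. Huang and Wong [HW99] decide solvability modulo a large prime in randomized time $d^{n^{O(n)}}(m\log p)^{O(1)}$, where $d$ bounds the degrees. Kayal [Kay05] removed the randomness for fixed $n$. Chakrabarti, Dwivedi and Saxena [CDS24] solve systems modulo $p^\ell$ in randomized polynomial time when $n+\ell$ is constant. Chistov and Karpinski [CK97], improving on Birch and McCann [BM67], bounded the precision $\ell$ that guarantees a solution in $\mathbb Z_p$; see also [Chi22]. Their bound on $\ell$ is doubly exponential in $n$. We are not aware of any completeness result for Problem 1. Our main theorem gives one.

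**Theorem 1.1 (Complexity of local solubility).** Problem 1 is coNEXP-complete under polynomial-time many-one reductions. So is the problem of deciding whether homogeneous integer polynomials, given by a circuit, have a nontrivial common zero over $\mathbb R$ and over every $\mathbb Q_p$. Both problems are hard already for explicitly listed quadratic equations.

The second problem is the hypothesis of the Hasse principle. The upper bounds follow from two further results.

**Theorem 1.2 (Least obstruction).** A system that has an obstruction has one of the form $p^\ell$ with $\ell\log p\le 2^{s^{O(1)}}$.

**Theorem 1.3 (Certificates).** There is a nondeterministic algorithm that takes the system, a prime $p$ and an integer $\ell\ge1$, runs in time
$$2^{(s+\log\ell)^{O(1)}}(\log p)^{O(1)},$$
and has an accepting run exactly when there is no solution modulo $p^\ell$.

Theorem 1.2 has the right shape: the least obstruction for $x_0=2$, $x_{i+1}=x_i^2$, $x_n(2y-1)=0$ is $2^{2^n+1}$. The dependence on $p$ in Theorem 1.3 is essential for us. The prime in Theorem 1.2 may have exponentially many digits, so a $p$-adic algorithm whose cost is polynomial in $p$ would not prove Theorem 1.1.

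Theorem 1.2 and the upper bounds in Theorem 1.1 use one analytic estimate, Fact 2.5. It is proved in the recent preprints [CT26, FSW26], and it is also a classical consequence of GRH. Theorem 1.3 and the lower bounds do not use it.

### 1.1 Proof overview

The usual recursions on dimension square the degree at each level, which leads to doubly exponential bounds. In each of our recursions, a level only multiplies the degree by a fixed singly exponential factor.

**Bounding the obstruction.** The Frobenius map shows that a component of a variety defined in degree $e$ in $N$ variables has generically transverse equations of degree $Ne$. This yields a singly exponential cover of any variety by smooth pieces (Section 3). Hensel's lemma then bounds $\ell$. Effective base change, the Lang–Weil bound and a count of prime ideals bound $p$ (Section 4).

**Locating solutions with few digits.** A solution modulo $p^\ell$ has exponentially many $p$-adic digits. We construct a list of rational coordinate systems, in one of which a few digits of each coordinate locate a solution (Section 5). The key point is that the radius of convergence of an implicit function is visible in Taylor coefficients of bounded order. For small $p$ we try all the digits.

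**Large primes.** For large $p$ we treat the digits symbolically (Section 6). A certificate is a tree. Each node rules out the generic residues, and its children handle the exceptional ones by adjoining a variable $t=H/p$. Since only $4n$ digits matter, a Jacobian computation shows that depth $4n+1$ suffices.

## 2 Preliminaries

### 2.1 Notation

We assume $1\le n,m\le s$. The $f_j$ have degree at most $d:=2^s$, and their coefficients have $2^{O(s)}$ bits. The *height* of an integer polynomial is the largest bit length of a coefficient. For algebraic numbers we use the logarithmic Weil height.

A quantity is *moderate* if it is at most $2^{s^{O(1)}}$, with an absolute implied constant. A product of $s^{O(1)}$ moderate quantities is moderate. An integer polynomial in $s^{O(1)}$ variables is moderate if its degree and height are.

We write $v$ for the $p$-adic valuation and its extensions, with $v(p)=1$. The valuation of a vector, matrix or polynomial is the least valuation of an entry or coefficient. *Integral* means of nonnegative valuation.

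Varieties are affine and are defined over $\Bbbk=\mathbb Q$ or $\mathbb F_p$. Their points are taken over $\overline\Bbbk$, and *components* are irreducible over $\Bbbk$. An inclusion between constructible sets remains true over every extension field.

### 2.2 Results from algebraic geometry

Let $g_1,\dots,g_r$ be polynomials in $N$ variables of degree at most $e$, where $e\ge2$.

**Fact 2.1** ([Hei83, Kol88]).

1. The degrees of the components of $V(g_1,\dots,g_r)$ sum to at most $e^N$. Cutting a variety by a hypersurface of degree $e$ multiplies this sum by at most $e$. A variety of degree $D$ is cut out by polynomials of degree at most $D$.
2. There are at most $(1+re)^N$ *zero patterns* $\{i:g_i(x)=0\}$. Over $\mathbb F_p$ they can be listed in time $(re)^{O(N^2)}(\log p)^{O(1)}$.

To list the patterns, add the polynomials one at a time and test each candidate with the effective Nullstellensatz. In particular, we can check inclusions between sets defined by Boolean combinations of the conditions $g_i=0$.

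**Fact 2.2** (Arithmetic Nullstellensatz and Bézout inequality [KPS01]). Suppose $g,g_1,\dots,g_r$ are integer polynomials of degree at most $e$ and height at most $h$. There is a bound $B=(Ne)^{O(N)}(h+\log r+1)$ with the following properties.

1. If $g$ vanishes on $V(g_1,\dots,g_r)$, then $ag^k\in(g_1,\dots,g_r)\mathbb Z[x]$ for some integers $a\neq0$ and $k\ge1$ with $k,\log|a|\le B$.
2. Every isolated point of $V(g_1,\dots,g_r)$ has height at most $B$.

**Fact 2.3** (Lang–Weil bound [CM06]). There is an absolute constant $C$ with the following property. If $Z$ is an absolutely irreducible $\mathbb F_p$-variety of degree $D$, if $g$ has degree at most $e$ and does not vanish on $Z$, and if $p>(De)^C$, then $Z$ has an $\mathbb F_p$-point with $g\ne0$.

**Fact 2.4** (Noether forms [Kal95]). For every $D$ and $N$ there are integer polynomials of degree and height $(2DN)^{O(1)}$ with the following property. Over any field, a polynomial of degree $D$ in $N$ variables is absolutely irreducible exactly when one of them is nonzero at its coefficient vector.

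### 2.3 Results from number theory

Cureton and Thorner [CT26, Theorem 1.1] prove that no Dedekind zeta function vanishes in the half-plane of real part greater than $31/32$; see also [Liu26]. Together with [FSW26, Theorem 1.1], this gives the following estimate, in the form recorded in [CGHN26, Section 3.1]. Under GRH it follows from [LO77].

**Fact 2.5.** Let $K$ be a number field with absolute discriminant $d_K$, and let $X>2$. The number of prime ideals of norm at most $X$ is
$$\operatorname{Li}(X)+O\big(X^{31/32}(\log d_K+[K:\mathbb Q]\log X)\big),$$
with an absolute implied constant.

### 2.4 Results from complexity theory

**Fact 2.6** (Isolation [VV86]). For each $t\ge1$ there is a distribution on affine subspaces of $\mathbb F_2^t$, possibly empty, such that each fixed nonempty set is met in exactly one point with probability at least $1/(8t)$.

We now prove the lower bounds.

**Proposition 2.7.** Both problems in Theorem 1.1 are coNEXP-hard for quadratic equations.

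*Proof.* Succinct 3SAT is NEXP-complete [PY86]. An instance is a Boolean circuit that maps the index of a clause to its three literals, in variables $X_i$ with $0\le i<2^k$. A *name* of $X_i$ is a prime $q\equiv4i+1\pmod{2^{k+2}}$ below $2^{Ck}$. By Linnik's theorem, every variable has a name if $C$ is a large constant.

Using [AKS04], build a Boolean circuit of polynomial size that outputs three integers $a_1,a_2,a_3$. Given a clause and names $q_1,q_2,q_3$ of its variables, it outputs $a_j=-q_j$ for a positive literal and $a_j=q_j$ for a negative one. On all other inputs it outputs $(a,a,a)$ with $a\in\{-1,2,-7\}$, and each of these three values occurs.

Introduce a variable $b$ with $b^2=b$ for each wire, and a quadratic equation for each gate. Add the equations $y_j^2=a_j$, where $a_j$ is written as a linear form in the output wires. Over a domain, this system is solvable exactly when some output consists of three squares.

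Suppose the formula is unsatisfiable. The outputs $2$, $-7$ and $-1$ give solutions over $\mathbb R$, over $\mathbb Z_2$, and over $\mathbb Z_p$ for $p\equiv1\pmod4$. For $p\equiv3\pmod4$, declare $X_i$ true when its least name is a square modulo $p$. A falsified clause gives three nonzero squares modulo $p$, and hence a solution in $\mathbb Z_p$.

Suppose instead that there is a satisfying assignment. By Dirichlet's theorem and quadratic reciprocity, there is a prime $p$, larger than all names, modulo which $-1$, $2$ and $-7$ are nonsquares and a name is a square exactly when its variable is true. Then there is no solution modulo $p$.

Finally, all solutions over $\mathbb Q_p$ are integral, and the homogenized system has no points at infinity. So the same reduction works for the projective problem. ∎

## 3 Degree and height bounds

### 3.1 Degree bounds from Frobenius

Let $R=\mathbb F_p[x_1,\dots,x_N]$ and let $q$ be a power of $p$. Each $g\in R$ can be written uniquely as $\sum_\alpha g_\alpha^qx^\alpha$, with $0\le\alpha_i<q$. We call the $g_\alpha$ the *parts* of $g$. They have degree at most $(\deg g)/q$.

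For an ideal $\mathfrak b$ in a localization of $R$, let $\mathfrak b^{[q]}$ be the ideal generated by the $q$th powers of its elements. The $x^\alpha$ remain a basis over $q$th powers after localizing. Hence
$$g\in\mathfrak b^{[q]}\iff\text{all parts of $g$ lie in }\mathfrak b.\tag{1}$$
This way of lowering degrees is used for test ideals by Blickle, Mustață and Smith [BMS08].

**Lemma 3.1.** Let $I\subset\Bbbk[x_1,\dots,x_N]$ be generated in degree at most $e$. Let $Z$ be a nonempty union of components of $V(I)$ of codimension $c$. Then there are $H_1,\dots,H_c\in I(Z)$ of degree at most $ce$ whose Jacobian has rank $c$ at some point of $Z$.

*Proof.* Assume $c\ge1$, and first let $\Bbbk=\mathbb F_p$. Let $R'$ be the semilocal ring at the generic points of $Z$, and put $\mathfrak a=I(Z)R'$. Choose $M$ with $\mathfrak a^M\subset IR'$. Fix generators of $I(Z)$, and generators of $I$ of degree at most $e$.

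Consider the products of $a$ generators of $I$ and $b$ generators of $I(Z)$ that lie outside $\mathfrak a^{[q]}$. Each lies outside $\mathfrak m^{[q]}$, where $\mathfrak m$ is the maximal ideal of the local ring at one of the generic points. Since $\mathfrak m$ has $c$ generators, $a+b\le c(q-1)$. Choose such a product $u$ with $a$ maximal, and then with $b$ maximal, and fix a corresponding $\mathfrak m$. Maximality gives $u\mathfrak a\subset\mathfrak a^{[q]}$ and $I^{a+1}\subset\mathfrak a^{[q]}$. The latter forces $b<M$.

Take all parts of the polynomials $ug$, where $g$ runs over the generators of $I(Z)$. By (1) they lie in $I(Z)$. Their degrees are at most $ce+O(1/q)$, hence at most $ce$ for large $q$.

We claim that they generate $\mathfrak m$. Otherwise, by Nakayama's lemma, they lie in $(t_1^2,t_2,\dots,t_c)$ for some regular system of parameters $t_i$. By (1), $ut_1\in(t_1^{2q},t_2^q,\dots,t_c^q)$. This implies $u\in\mathfrak m^{[q]}$, a contradiction. So $c$ of these parts generate $\mathfrak m$. Since $\mathbb F_p$ is perfect, their differentials are generically independent on that component.

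Now let $\Bbbk=\mathbb Q$. For all but finitely many $p$, the reduction of $Z$ is reduced and is a union of codimension $c$ components of the reduction of $V(I)$. Also, for all but finitely many $p$, every polynomial of degree at most $ce$ vanishing on this reduction lifts to one of degree at most $ce$ vanishing on $Z$. Apply the first case at one such prime and lift. ∎

**Lemma 3.2.** Let $\mathfrak p\subset R$ be a prime of height $c$. Suppose that $H_1,\dots,H_c$ have degree at most $e$ and generate $\mathfrak pR_{\mathfrak p}$. For every $g\in\mathfrak p$ there is an identity
$$\omega g=\sum_i a_iH_i,\qquad\omega\notin\mathfrak p,\quad\deg\omega\le ce,\quad\deg a_i\le\deg g+ce.$$

*Proof.* Write $hg=\sum b_iH_i$ with $h\notin\mathfrak p$, and put $\Pi=\prod H_i^{q-1}$. Then
$$h\Pi\cdot g^q=\sum_iH_i^q\cdot b_ig^{q-1}\prod_{j\ne i}H_j^{q-1}.$$
Since $h\Pi\notin(\mathfrak pR_{\mathfrak p})^{[q]}$, some part $\omega=(h\Pi)_\alpha$ lies outside $\mathfrak p$. Take the $\alpha$-parts of both sides. The degree bounds hold once $q$ is large. ∎

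### 3.2 Height bounds

**Lemma 3.3.** In the setting of Fact 2.2, let $Z$ be a component of $V=V(g_1,\dots,g_r)$, and let $e'\ge1$. The polynomials of degree at most $e'$ in $I(Z)$ have an integer basis of height $(Nee')^{O(N)}(h+\log r+1)$.

*Proof.* Let $g\in\overline{\mathbb Q}[x]$ have degree at most $e'$ and be nonzero on a geometric component $Z_1$ of $Z$. Choose a multiple $G$ of $g$, of degree at most $e'+e^N$, that vanishes on every other geometric component of $V$ but not on $Z_1$. The graph of $1/G$ over $Z_1\setminus V(G)$ has degree $\delta\le(ee')^{O(N)}$.

Cut this graph successively by $\dim Z$ hyperplanes $x_i=a_i$, keeping the intersection nonempty and of the expected pure dimension. At each step, choose a coordinate that is nonconstant on some geometric component. It omits at most $\delta$ values there, as one sees on a general curve section. It takes at most $\delta$ values on components where it is constant. So we can take $a_i\in\{0,\dots,2\delta\}$.

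We obtain a point of $Z$ with $g\ne0$ that is isolated in the intersection of $V$ with these hyperplanes. Fact 2.2 bounds its height. The space in question is therefore the common kernel of at most $\binom{N+e'}N$ evaluations at such points. Its reduced echelon basis is rational, and Cramer's rule gives the bound. ∎

### 3.3 Smooth covers

The next result may be compared with the stratifications in [GV95, CK97], whose bounds are doubly exponential.

**Proposition 3.4.** Let $V\subset\mathbb A^N$ be defined over $\Bbbk$ in degree at most $e$. There is a list of $(Ne)^{N^{O(1)}}$ pairs $(Z,H)$ such that:

1. $H$ is a tuple of polynomials of degree at most $N^{2N+1}e$.
2. $Z\subset V$ is a component of $V(H)$ whose codimension is the length of $H$.
3. Every $x\in V$ is *covered* by some pair: $x\in Z$, and the members of $H$ have independent differentials at $x$.

If $\Bbbk=\mathbb Q$ and $V$ is defined by moderately many moderate polynomials, then all the $H$ can be taken moderate.

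A point covered by $(Z,H)$ is smooth on $Z$ and lies on no other component of $V(H)$.

*Proof.* We describe a recursive procedure on ideals $I$, starting with the given equations. For each component $Z$ of $V(I)$, output $(Z,H)$ with $H$ from Lemma 3.1. Choose a maximal Jacobian minor $J_Z$ of $H$ that does not vanish on $Z$. For each set $T$ that occurs as the set of all components through a point of $V(I)$, call the procedure on $I+(J_Z:Z\in T)$. Stop after depth $N$.

Each level multiplies the generating degree by at most $N^2$. Fact 2.1 bounds the number of sets $T$. Over $\mathbb Q$, Lemma 3.3 shows that each level multiplies the height bound by a moderate factor.

Let $x\in V(I)$, and let $T$ be its set of components. If $J_Z(x)\neq0$ for some $Z\in T$, then $x$ is covered. Otherwise $x$ passes to the call for $T$, and the local dimension at $x$ drops. This can happen at most $N$ times. ∎

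## 4 Base change and the least obstruction

Fix a list as in Proposition 3.4 for $V=V(f_1,\dots,f_m)$ over $\mathbb Q$. The letter $B$ denotes a sufficiently large moderate number.

### 4.1 The exponent

We run the induction of Greenberg [Gre66] along the smooth cover.

**Proposition 4.1.** There is a moderate $\ell$ such that, for every $p$, a solution modulo $p^\ell$ implies a solution in $\mathbb Z_p$.

*Proof.* Build a tree with root $V$, whose children are the components of $V$. For each node $Y$ below the root, choose a pair $(Z,H)$ covering a dense subset of $Y$. Take a maximal Jacobian minor of $H$, and one equation of each component of $V(H)$ other than $Z$, all nonzero on $Y$. Let $J$ be their product. By Lemma 3.3 we can take $J$ moderate, with a bound independent of $Y$. Also $V(H)\setminus V(J)\subset V$. The children of $Y$ are the components of $Y\cap V(J)$.

The tree has depth at most $n+1$, so all its nodes have moderate degree. By Lemma 3.3, applied level by level, each node has a moderate set of moderate equations. Include $H$ among the equations of $Y$, and use the $f_j$ at the root.

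Suppose there is no solution in $\mathbb Z_p$. Fix $x\in\mathbb Z_p^n$. Let $\nu_Y$ be the least valuation at $x$ of an equation of $Y$. Let $\nu_Y'$ be the maximum of $\nu$ over the children of $Y$, or zero if there are none.

For each child choose an equation of least valuation at $x$. Their product vanishes on $Y\cap V(J)$, so Fact 2.2 gives
$$\min\{\nu_Y,v(J(x))\}\le B(1+\nu_Y').$$
If $\nu_Y>2v(J(x))$, Hensel's lemma gives $x'\in\mathbb Z_p^n$ with $H(x')=0$ and $v(x'-x)>v(J(x))$. Then $J(x')\ne0$, so $x'\in V$, which is impossible. Hence $\nu_Y\le2B(1+\nu_Y')$. At the root, this inequality follows directly from Fact 2.2.

Induction gives $\min_jv(f_j(x))\le(4B)^{n+2}$. Any larger $\ell$ works. ∎

### 4.2 The prime

Koiran [Koi96] combined height bounds with effective Chebotarev estimates to study complex solvability. Garg, Oliveira and Saxena [GOS25] applied Kaltofen's bounds and Lang–Weil to geometric components over small number fields. We use both techniques here.

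**Lemma 4.2.** To each $Z$ in the list one can attach a number field $K_Z$, with $[K_Z:\mathbb Q]$ and $\log d_{K_Z}$ moderate, such that:

1. If there is a solution in $\mathbb Z_p$, then some $K_Z$ embeds in $\mathbb Q_p$.
2. If $p>2^B$ and some $K_Z$ embeds in $\mathbb Q_p$, then there is a solution in $\mathbb Z_p$.

*Proof.* Choose coordinates $x'$ forming a transcendence basis of $\mathbb Q(Z)$. Choose a linear form $y$ with moderate integer coefficients that generates $\mathbb Q(Z)$ over $\mathbb Q(x')$. Let $F(x',y)$ be their irreducible integer relation.

On $Z$ we have relations $B_ix_i=A_i$, with $A_i,B_i\in\mathbb Z[x',y]$ of moderate degree and $B_i$ nonzero on $Z$. They arise by differentiating the relation between $x'$ and $y+\varepsilon x_i$ at $\varepsilon=0$. By Lemma 3.3 and linear algebra, $F,A_i,B_i$ can be taken moderate.

Let $F_1$ be an absolutely irreducible factor of $F$ with one coefficient equal to $1$, and let $K_Z$ be its coefficient field. By Gelfond's inequality, the coefficients have moderate height. This bounds the discriminant as claimed. Moreover, $F$ is a scalar multiple of the norm of $F_1$, so $\mathbb Q(Z)$ is the fraction field of $K_Z[x',y]/(F_1)$.

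A solution in $\mathbb Z_p$ is a smooth $\mathbb Q_p$-point of some $Z$. The corresponding local ring is integrally closed, so it contains $K_Z$. Evaluation embeds $K_Z$ in $\mathbb Q_p$. This proves (1).

For (2), a nonzero algebraic number of moderate degree and height is a unit at all primes above $p$ when $p>2^B$. Apply this to the nonzero coefficients of $F_1$ and to a nonzero value of a Noether form. It follows that $F_1$ reduces to an absolutely irreducible polynomial over $\mathbb F_p$ that involves $y$. Likewise,
$$\operatorname{Res}_y\Big(F,\ \partial_yF\prod_iB_i\Big)\in\mathbb Z[x']$$
remains nonzero modulo $p$. Fact 2.3 gives an $\mathbb F_p$-zero of $F_1$ at which this resultant is nonzero. There $F$ vanishes, while $\partial_yF$ and the $B_i$ do not. Lift it to a $\mathbb Z_p$-zero of $F$. Then $x_i=A_i/B_i$ is an integral point of $Z$. ∎

**Proposition 4.3.** If there is no solution in $\mathbb Z_p$ for some $p$, then this happens for some $p$ with $\log p$ moderate.

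*Proof.* Let $L$ be the compositum of the Galois closures of the $K_Z$, and let $\Gamma$ be its Galois group. Then $\log|\Gamma|$ is moderate, and $\log d_L\le|\Gamma|\sum_Z\log d_{K_Z}\le2^B$.

We may assume $p>2^B$, so that $p$ is unramified in $L$. Let $\sigma$ be a Frobenius element at $p$, of order $o$. By Lemma 4.2(2), $\sigma$ fixes no embedding of any $K_Z$ in $L$. By Lemma 4.2(1), it suffices to find a small unramified prime whose Frobenius generates a conjugate of $\langle\sigma\rangle$.

For $g\in\Gamma$, let $\psi(g)$ count the $h\in\Gamma$ for which $h^{-1}gh$ generates $\langle\sigma\rangle$. Möbius inversion gives
$$\psi(g)=\sum_{j\mid o}\mu(j)\,\frac oj\cdot\#\{\text{fixed points of $g$ on }\Gamma/\langle\sigma^j\rangle\}.$$
At an unramified Frobenius element, the last factor counts the primes of degree one in the fixed field of $\sigma^j$. Apply Fact 2.5 to these fields, and use Minkowski's bound $|\Gamma|=O(\log2d_L)$. Summing over unramified primes $q$, we get
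$$\sum_{q\le X}\psi(\mathrm{Frob}_q)=\varphi(o)\operatorname{Li}(X)+O\big((\log2d_L)^4X^{31/32}\log X\big).$$
This is positive for some $X=2^{O(B)}$. ∎

## 5 Coordinates in which few digits matter

Fix $p$ and $\ell$. In Sections 5, 6.1 and 6.2 we replace $s$ by $s+\lceil\log_2\ell\rceil$, so that $\ell$ is moderate. Moderate bounds never depend on $p$. A computation is *efficient* if its running time is a moderate multiple of $(\log p)^{O(1)}$.

Locating $p$-adic points through derivatives goes back to Cohen [Coh69]. To control the orders of the derivatives, we make them new unknowns. The equations then keep degree $d$ at every level.

### 5.1 Charts

A *chart of level $k$* consists of:

- a nonempty open set $\Omega\subset\mathbb A^n_{\mathbb Q}$;
- regular functions $U=(U_1,\dots,U_N)$ and $G=(G_1,\dots,G_k)$ on $\Omega$;
- a system $E(u,y,c)$ of $N$ integer polynomials, of degree at most $d$ in $(u,y)$, where $y=(x_{k+1},\dots,x_n)$ and $c=(c_1,\dots,c_k)$.

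We require that $x\mapsto(U(x),y,G(x))$ identifies $\Omega$ with the $\mathbb Q$-scheme $E=0$, and that $\partial E/\partial u$ is invertible on this scheme. Thus $(G,y)$ are étale coordinates on $\Omega$.

At level zero take $\Omega=\mathbb A^n$ and
$$U=(x_1,\dots,x_n,\ f_1/p^\ell,\dots,f_m/p^\ell),\tag{2}$$
with equations $u_i=x_i$ and $p^\ell u_{n+j}=f_j(x)$.

Put $\ell_k=(14d)^k\ell$. Given a chart of level $k<n$, write $y=(z,y')$. Let $\partial$ be the derivation that kills $G$ and $y'$ and has $\partial z=1$. Choose integers
$$0\le\rho\le2\ell_k+1,\qquad\mu\ge1,\qquad b\ge0,\qquad\mu+b\le6d\ell_k.$$
Put $U^{[i]}=p^{\rho i}\partial^iU/i!$, and choose an index $a$ with $U_a^{[\mu]}\neq0$. The corresponding *successor* is defined on $\Omega'=\{U_a^{[\mu]}\ne0\}$ by
$$U'=\big(U^{[0]},\dots,U^{[\mu]},\ z,\ p^b/U_a^{[\mu]}\big),\qquad G_{k+1}=p^{2-b}U_a^{[\mu-1]}.$$
Its unknowns are $(\gamma_0,\dots,\gamma_\mu,z,w)$, and its equations are
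$$E\Big(\sum_{i\le\mu}\gamma_iS^i,\ z+p^\rho S,\ y',\ c\Big)\equiv0\pmod{S^{\mu+1}},\qquad p^2\gamma_{\mu-1,a}=p^bc_{k+1},\qquad w\gamma_{\mu,a}=p^b.\tag{3}$$

This is again a chart. The first block forces $\gamma_i=U^{[i]}$. Moreover $\partial G_{k+1}=\mu p^{2-b-\rho}U_a^{[\mu]}$ is invertible on $\Omega'$, so the new coordinates are étale. From now on, "chart" means one obtained from (2) by taking successors. Every list $U$ then begins with (2).

The number of charts and their lengths $N$ are moderate. Suppose the functions of a chart have numerators and a common denominator $\Delta$ of degree at most $e$, with $\Omega=\{\Delta\neq0\}$. Cramer's rule gives $\partial=J^{-1}\sum_jJ_j\,\partial/\partial x_j$, where $J$ and the $J_j$ have degree at most $2ne$ and $J$ is invertible on $\Omega$. An $i$th derivative then has denominator $\Delta^{i+1}J^{2i}$ and numerator of degree $O(ine)$. So a successor multiplies the degree bound by $O(n\mu)$, and the same formulas bound the heights. Thus all the functions can be computed efficiently, with moderate degree and with height a moderate multiple of $\log p$.

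**Lemma 5.1.** Let $(u,y,c)$ be an integral vector over any valued extension of $\mathbb Q_p$. If a chart of level $k$ satisfies $v(E(u,y,c))\ge\ell_k$, then $\partial E/\partial u$ is invertible there, and its inverse has valuation at least $-\ell_k$.

*Proof.* This is clear at level zero. Put $\lambda=\ell_k$, and take an integral vector satisfying (3) to precision $\ell_{k+1}=14d\lambda$. We may assume that the field is complete and algebraically closed. Write $\gamma(S)=\sum\gamma_iS^i$. Let $A(S)$ and $E_z(S)$ be $\partial E/\partial u$ and $\partial E/\partial z$ evaluated at $(\gamma(S),z+p^\rho S,y',c)$.

On the disc $v(S)\ge\lambda/(\mu+1)$ we have $v(E)\ge\lambda$. By induction, $v(A(S)^{-1})\ge-\lambda$ on this disc. Cauchy's estimate shows that the coefficients of $A^{-1}$ up to order $\mu$ have valuation at least $-2\lambda$.

Let $\kappa$ be the coefficient of $S^{\mu-1}$ in entry $a$ of $-A^{-1}E_z$. Differentiating the first block of (3) in $S$ gives
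$$v(p^\rho\kappa-\mu\gamma_{\mu,a})\ge14d\lambda-2\lambda.$$
The last equation gives $v(\gamma_{\mu,a})\le b$, so $v(\mu\gamma_{\mu,a})\le6d\lambda$. Hence $v(\kappa)\le6d\lambda$.

Now solve the linearization of (3) with an arbitrary integral right-hand side $(r_0,r_1,r_2)$. The first block gives
$$\delta\gamma\equiv A^{-1}r_0-A^{-1}E_z\,\delta z\pmod{S^{\mu+1}}.$$
The second equation determines $\delta z$, with $v(\delta z)\ge-2\lambda-6d\lambda$. Then $v(\delta\gamma)\ge-4\lambda-6d\lambda$. The third determines $\delta w$, with $v(\delta w)\ge-4\lambda-12d\lambda$. All three bounds are at least $-14d\lambda$. ∎

### 5.2 Moving a solution

Call a complete discretely valued extension $K$ of $\mathbb Q_p$ *unramified* if $p$ is a uniformizer. Write $O_K$ for its valuation ring. A point $x\in\Omega(K)$ is *integral for the chart* if $U(x)$ and $G(x)$ are integral. By (2), such a point solves the system modulo $p^\ell$.

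**Lemma 5.2.** Let $x$ be integral for a chart of level $k<n$, over an unramified field $K$. There are a successor and an element $g_0\in O_K$ with the following property. For every unramified $K'\supset K$ and every
$$c_{k+1}\in g_0+p^{4+2v(\mu)}O_{K'},$$
the successor has an integral point over $K'$ with $G$-values $(G(x),c_{k+1})$.

*Proof.* Put $\lambda=\ell_k$. Fix $y'$ and $c=G(x)$, and omit them from the notation. Let $u(S)\in K[[S]]^N$ be the unique formal solution of $E(u(S),z+S)=0$ with $u(0)=U(x)$.

*A convergence test.* Let $\rho\ge0$. Suppose that $\eta\in O_K[S]^N$ satisfies
$$\eta(0)=U(x),\qquad v\big(E(\eta(S),z+p^\rho S)\big)>2\lambda.\tag{4}$$
We claim that $u(p^\rho S)$ has integral coefficients. Apply Lemma 5.1 at every point of the closed unit disc. By the maximum principle, the inverse Jacobian lies in $p^{-\lambda}O_K\langle S\rangle$, where $O_K\langle S\rangle$ is the ring of restricted power series. Newton iteration therefore converges to an exact solution in $O_K\langle S\rangle^N$. It leaves the constant term unchanged, so this solution is $u(p^\rho S)$.

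A constant $\eta$ satisfies (4) for $\rho=2\lambda+1$. Let $\rho$ be the least nonnegative integer for which
$$\gamma(S):=u(p^\rho S)=\sum_i\gamma_iS^i$$
is integral. Put $b_i=v(\gamma_i)$. Since $z+p^\rho S$ is an entry of $\gamma$, we have $b_1\le\rho$.

*A large coefficient of bounded order.* We claim that $b_i\le2i$ for some $1\le i\le2d\lambda$. Otherwise $\rho\ge3$, and the $i$th coefficient of $\gamma(S/p)$ has valuation greater than $i$ throughout this range. Let $\eta$ be the truncation of $\gamma(S/p)$ to degree $2\lambda$. Up to order $2d\lambda$, the two series are integral and agree modulo $p^{2\lambda+1}$. But $E(\eta,z+p^{\rho-1}S)$ has degree at most $2d\lambda$. So (4) holds with $\rho-1$, contrary to the choice of $\rho$.

*The successor.* Let $i_0\ge1$ be least with $b_{i_0}\le2i_0$. Choose $\mu\ge i_0$ minimizing $b_\mu+\mu$. Put $b=b_\mu$, and choose $a$ with $v(\gamma_{\mu,a})=b$. Then
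$$\mu+b\le3i_0\le6d\lambda,\qquad b_{\mu-1}\ge b-2,\qquad b_{\mu+j}\ge b-j\quad(j\ge0).\tag{5}$$
The middle inequality follows from the choice of $i_0$ if $\mu=i_0$, and from the choice of $\mu$ otherwise. Take the successor with parameters $(\rho,\mu,b,a)$.

For $t\in p^2O_{K'}$, the solution $(\gamma(t),z+p^\rho t)$ of $E=0$ gives a point $x_t\in\Omega(K')$. We have $U^{[i]}(x_t)=\gamma^{(i)}(t)/i!$, which is integral. By (5), $U_a^{[\mu]}(x_t)$ has valuation exactly $b$. Thus $U'(x_t)$ is integral. Finally,
$$G_{k+1}(x_t)=\sum_{j\ge0}g_jt^j,\qquad g_j=p^{2-b}\binom{\mu-1+j}j\gamma_{\mu-1+j,a}.$$
Put $\nu=v(\mu)$. By (5), $v(g_0)\ge0$, $v(g_1)=2+\nu$, and $v(g_j)\ge3-j$ for $j\ge2$. Substitute $t=p^{2+\nu}t'$. The linear coefficient then has valuation $4+2\nu$, and the higher coefficients have larger valuations that tend to infinity. By Hensel's lemma, the values for $t'\in O_{K'}$ fill the stated ball. ∎

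**Corollary 5.3.** For moderate $p$, solvability modulo $p^\ell$ can be decided in moderate time.

*Proof.* A solution gives an integral $\mathbb Q_p$-point at level zero. Apply Lemma 5.2 $n$ times, each time choosing $c_{k+1}$ to be a nonnegative integer below $p^{4+2v(\mu)}\le p^4\mu^2$.

So it suffices to enumerate the charts of level $n$ and these vectors $c$. Each fibre $G=c$ is finite. By elimination, compute for every coordinate a nonzero squarefree integer polynomial vanishing on the fibre. Find its roots in $\mathbb Z_p$ to precision $p^\ell$, which takes time polynomial in $p$, $\ell$, its degree and its height. Test all combinations of these roots in the original congruences. ∎

## 6 Certificates of local insolubility

In Sections 6.1 and 6.2, $p$ exceeds a sufficiently large moderate bound.

### 6.1 Reduction to simple roots

Let $K_0=\mathbb Q_p$. Let $K_k$ be the completion of $K_{k-1}(\tau_k)$ for the Gauss valuation. These fields are unramified, and $K_n$ has residue field $\mathbb F_p(\tau_1,\dots,\tau_n)$.

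Call $c\in K_n^n$ *generic* if $c_k-p^4\tau_k\in O_{K_{k-1}}$ for every $k$. Substituting one variable at a time shows that a generic $c$ satisfies
$$v(g(c))\le v(g)+4n\deg g\qquad\text{for every nonzero integer polynomial }g.\tag{6}$$
In particular, its coordinates are algebraically independent over $\mathbb Q$. The derivations $\partial/\partial\tau_i$ extend continuously to $K_n$ and preserve its valuation ring. The matrix $\partial c/\partial\tau$ is triangular, and
$$\det(\partial c/\partial\tau)=p^{4n}.\tag{7}$$

The *reduction* of a nonzero polynomial over a valued field is obtained by scaling it to valuation zero and passing to the residue field.

**Proposition 6.1.** One can efficiently compute a moderate list $\mathcal Q$ of primitive polynomials in $\mathbb Z[c_1,\dots,c_n,Y]$, of moderate degree, such that:

1. If some $Q\in\mathcal Q$ has a zero $(c,Y)\in\mathbb Z_p^{n+1}$ with $c$ algebraically independent over $\mathbb Q$, then the system is solvable modulo $p^\ell$.
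2. If the system is solvable modulo $p^\ell$, then for some $Q\in\mathcal Q$ and some generic $c$, the reduction of $Q(c,Y)$ has a simple root in $\mathbb F_p(\tau)$.

*Proof.* Fix a chart of level $n$. The field $\mathcal F=\mathbb Q(x)$ has moderate degree $D$ over $\mathbb Q(G)$. Bézout's inequality bounds the degrees of the minimal polynomials used below, so they can be computed efficiently by linear algebra.

Find a primitive element $T=\sum_i\lambda_0^ix_i$ by maximizing the degree of the minimal polynomial over a moderate range of integers $\lambda_0$. Let $P\in\mathbb Z[c,Y]$ be its minimal polynomial with denominators cleared. For $1\le i\le D$, put
$$\pi_i=(\partial_Y^iP)(G,T)/i!\ \in\mathcal F^\times.$$

Put $t=\lceil\log_2D\rceil+1$, $r=8t^2$ and $M=n+m$. Identify $\{1,\dots,D\}$ with a subset of $\mathbb F_2^t$. Consider all elements
$$\theta=\Big(\lambda'+\sum_{j=1}^r\lambda^j\beta_j\Big)^{M+1}+\sum_{i=1}^Mp^iU_i^{M+1},\qquad\beta_j=p^{-e_j}\prod_{i\in A_j}\pi_i.\tag{8}$$
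Here each $A_j$ is the intersection of $\{1,\dots,D\}$ with an affine subspace. The integers $e_j$ range over a moderate interval specified below, and $\lambda,\lambda'$ are integers with $0\le\lambda\le rD$ and $0\le\lambda'\le MD$. There are moderately many choices. Let $\mathcal Q$ consist of the primitive integer minimal polynomials of those $\theta$ that generate $\mathcal F$ over $\mathbb Q(G)$, for all charts.

For (1), the zero defines an embedding $\mathcal F\to\mathbb Q_p$ under which $\theta$ is integral. Among the $M+1$ terms of (8), the nonzero ones have distinct valuations modulo $M+1$. So each term is integral. Thus $v(U_i)>-1$ for $i\le M$, and (2) gives a solution.

For (2), apply Lemma 5.2 along $K_0\subset\dots\subset K_n$. Since $\mu<p$, we may take $c_k=g_0+p^4\tau_k$. We obtain a chart with an integral point whose $G$-value $c$ is generic. This point defines an embedding $\iota_0:\mathcal F\to K_n$. Let $\iota$ range over the other $D-1$ embeddings into $\overline{K_n}$ that send $G$ to $c$.

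We first show, by a valuative form of Thom's lemma, that each set
$$B_\iota=\{i:v(\iota\pi_i/\iota_0\pi_i-1)\le0\}$$
is nonempty. The reduction of $P\big(c,\iota_0T+(\iota T-\iota_0T)S\big)$ vanishes at $S=0$ and $S=1$. Its degree $k$ therefore satisfies $2\le k\le D<p$. Its derivative of order $k-1$ is a nonconstant linear polynomial, and so takes different values at $0$ and $1$. Hence $k-1\in B_\iota$.

By Fact 2.6 and a union bound, there are $A_1,\dots,A_r$ such that every $B_\iota$ meets some $A_j$ in exactly one element. Choose $e_j$ so that $\iota_0\beta_j$ is a unit. Applying (6) to the coefficients of the minimal polynomials of the $\pi_i$ gives a moderate bound on $|e_j|$. This is the interval used in (8).

For each $\iota$, we now have $v(\iota\beta_j-\iota_0\beta_j)\le0$ for some $j$. A polynomial of degree at most $r$ and valuation at most zero takes values of valuation at most zero outside $r$ residue classes. So some allowed $\lambda$ gives
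$$v\Big(\sum_j\lambda^j(\iota\beta_j-\iota_0\beta_j)\Big)\le0\qquad\text{for all }\iota.$$
As a polynomial in $\lambda'$, the difference $\iota\theta-\iota_0\theta$ has degree $M$. Its leading coefficient is $M+1$ times the last sum. So some allowed $\lambda'$ gives $v(\iota\theta-\iota_0\theta)\le0$ for all $\iota$.

This $\theta$ generates $\mathcal F$. The root $\iota_0\theta\in K_n$ is integral, and no other conjugate has the same residue. Its residue is the required simple root. ∎

### 6.2 The certificate tree

We first certify the absence of $\mathbb F_p$-points. An *emptiness certificate* for an $\mathbb F_p$-variety $V$ is a list of triples $(A,B,\phi)$ of polynomials over $\mathbb F_p$, where $\phi$ is univariate and has no root in $\mathbb F_p$. Every point of $V$ must satisfy $B\ne0$ and $\phi(A/B)=0$ for some triple.

A certificate of moderate length and degree can be checked efficiently, using Fact 2.1 and $\gcd(\phi,T^p-T)$. It excludes points over $\mathbb F_p(\tau)$ as well, because $\phi$ has no root in that field.

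**Lemma 6.2.** Let $V$ be defined over $\mathbb F_p$ in moderate degree and $s^{O(1)}$ variables. If $V(\mathbb F_p)=\emptyset$, then $V$ has an emptiness certificate of moderate length and degree.

*Proof.* Let $(Z,H)$ cover $x\in V$, as in Proposition 3.4. By Fact 2.3, $Z$ has $r\ge2$ geometric components. They are defined over $\mathbb F_{p^r}$ and are permuted cyclically by Frobenius. The point $x$ lies on exactly one of them.

Fix a basis over $\mathbb F_{p^r}$ for the polynomials of degree at most $\deg Z$ that vanish on the other components. Some member $g$ has $g(x)\ne0$, and all its other conjugates vanish at $x$. Let $\alpha$ generate $\mathbb F_{p^r}$, with minimal polynomial $\phi$. Take the coefficientwise traces $A=\operatorname{Tr}(\alpha g)$ and $B=\operatorname{Tr}(g)$. Then $B(x)\neq0$ and $A(x)/B(x)=\alpha$. Only moderately many triples arise. ∎

We now define the certificate for one $Q\in\mathcal Q$. Its steps are dilatations, as in Néron's smoothening process [BLR90].

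A node of depth $k$ has variables $w=(c_1,\dots,c_n,t_1,\dots,t_k)$. The path to it specifies polynomials $H_i\in\mathbb Z[c,t_1,\dots,t_{i-1}]$ for $i\le k$. Put $F_i=H_i-pt_i$. Let $W\subset\mathbb A^{n+k}_{\mathbb F_p}$ be the set where $H_1,\dots,H_k$ vanish and have independent differentials. Nodes of depth $4n+1$ are leaves and carry no further data. Every other node carries the following.

- **(C1)** A list of identities $\omega Q=p^jR+\sum_iA_iF_i$ in $\mathbb Z[w,Y]$, with $\omega\in\mathbb Z[w]$.
- **(C2)** For each identity and each maximal Jacobian minor $\Delta$ of $(H_1,\dots,H_k)$, an emptiness certificate for the system modulo $p$
$$H_1=\dots=H_k=R=0,\qquad\xi\,\Delta\,\omega\,\partial_YR=1.$$
Here $\xi$ is a new variable, and $\Delta=1$ when $k=0$.
- **(C3)** A list of children $H_{k+1}\in\mathbb Z[w]$. At each point of $W$ where all the $\omega R$ vanish identically in $Y$, some child must vanish and have differential independent of $dH_1,\dots,dH_k$.

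These conditions can be checked efficiently if the tree, the lists and the degrees are moderate, and the heights are a moderate multiple of $\log p$. We call such a tree *small*.

**Lemma 6.3 (Soundness).** If every $Q\in\mathcal Q$ has a tree, then there is no solution modulo $p^\ell$.

*Proof.* Otherwise take $Q$ and a generic $c$ from Proposition 6.1(2). We descend the tree of $Q$, keeping an integral solution $w$ of $F=0$ over $K_n$ whose residue $\bar w$ lies in $W$. At the root take $w=c$.

Suppose that some $\omega R$ is nonzero at $\bar w$ as a polynomial in $Y$. By (C1), $R(\bar w,Y)$ is then a nonzero scalar multiple of the reduction of $Q(c,Y)$. It has a simple root in $\mathbb F_p(\tau)$, contrary to (C2). So (C3) supplies a child, and we extend $w$ by $t_{k+1}=H_{k+1}(w)/p$. In this way we reach depth $k=4n+1$.

Differentiating $F(w)=0$ gives $(\partial F/\partial w)(\partial w/\partial\tau)=0$. Both matrices are integral, and the first has a maximal minor that is a unit. By duality of Plücker coordinates, each maximal minor of the second is an integral multiple of the complementary minor of the first. In particular, $\det(\partial F/\partial t)=(-p)^k$ divides $\det(\partial c/\partial\tau)$. This contradicts (7). ∎

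**Lemma 6.4 (Completeness).** If there is no solution modulo $p^\ell$, then every $Q\in\mathcal Q$ has a small tree.

*Proof.* Consider a node of depth $k\le4n$ whose $H_i$ have degree at most $e$, with $e\ge2$. We use two observations. First, every point of $W$ lifts to an integral solution of $F=0$ over an unramified field, by Hensel's lemma. Second, if we change its vector $c$ by a multiple of $p^{k+1}$ and recompute $t_i=H_i/p$, its residue does not change.

*The identities.* Let $\mathfrak p\subset\mathbb F_p[w]$ be the prime of a component of $W$. The $H_i$ generate it locally. Start with $\omega=1$, $j=0$ and $R=Q$.

Suppose all $Y$-coefficients of $R$ lie in $\mathfrak p$ modulo $p$. Apply Lemma 3.2 to each of them, multiply the resulting multipliers, and lift to $\mathbb Z$. This gives $\omega_1$, outside $\mathfrak p$ modulo $p$, with
$$\omega_1R=\sum_iA_i'H_i+pR'=p\Big(R'+\sum_iA_i't_i\Big)+\sum_iA_i'F_i.$$
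Replace $\omega$ by $\omega\omega_1$, increase $j$ by one, and take the expression in parentheses as the new $R$. The degree in $Y$ does not increase. The total degrees increase by $O(ne\deg Q)$.

To bound the number of repetitions, lift a point of this component at which $\omega\ne0$. Replace its vector $c$ by $c+p^{k+1}\tau$, with $\tau$ indeterminate. The identity shows that $p^j$ divides $Q(c+p^{k+1}\tau,Y)$. Since $Q$ is primitive, $j\le(k+1)\deg Q$.

So the process stops with $\omega R\notin\mathfrak p[Y]$ modulo $p$. All degrees are at most a moderate multiple of $e$. Doing this for every component gives (C1).

*The emptiness certificates.* Suppose a system in (C2) has an $\mathbb F_p$-point. Lift its $w$-part to a solution of $F=0$ in $\mathbb Z_p$. By the second observation, we may take $c$ algebraically independent over $\mathbb Q$. Lift the simple root of $R$ to $Y\in\mathbb Z_p$. Since $\omega(w)$ is a unit, $Q(c,Y)=0$. This contradicts Proposition 6.1(1). So Lemma 6.2 supplies (C2).

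*The children.* Let $V'$ be defined modulo $p$ by the $H_i$ and the $Y$-coefficients of all the $\omega R$. It contains no component of $W$, so its local dimension at a point of $W\cap V'$ is less than $n$.

Apply Proposition 3.4 to $V'$. A tuple covering such a point has more than $k$ independent differentials there. One of them is therefore independent of $dH_1,\dots,dH_k$. Take as children all members of all the tuples, lifted to coefficients in $[0,p)$. This gives (C3).

Each level multiplies $e$ by a fixed moderate factor, and there are $4n+1$ levels. So all degrees are moderate, and hence so are the branching and the size of the tree. Each repetition in (C1) adds at most a moderate multiple of $\log p$ to the heights. The tree is small. ∎

### 6.3 Proof of main theorems

*Proof of Theorem 1.3.* The lower bounds on $p$ used above are moderate and independent of $p$. Below their maximum, use Corollary 5.3. Above it, compute $\mathcal Q$, guess a small tree for each member, and check the trees. Lemmas 6.3 and 6.4 prove correctness. ∎

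*Proof of Theorem 1.2.* Take $p$ from Proposition 4.3 and $\ell$ from Proposition 4.1. ∎

*Proof of Theorem 1.1.* Hardness is Proposition 2.7. To show that an obstruction exists, guess $p$ and $\ell$ within the bound of Theorem 1.2, test that $p$ is prime [AKS04], and run the algorithm of Theorem 1.3. This takes nondeterministic time $2^{s^{O(1)}}$.

Homogeneous polynomials have a nontrivial zero over $\mathbb Q_p$ exactly when the system $f=0$, $\sum_ix_iy_i=1$ has a solution in $\mathbb Z_p$. The real condition can be decided in polynomial space [Can88]. So the projective problem is also in coNEXP. ∎

## 7 Conclusion & open problems

We have shown that the existence of a congruence obstruction is NEXP-complete, and that the least obstruction is at most doubly exponential. Two questions remain.

- Can the trees of Section 6 be constructed deterministically within the time bound of Theorem 1.3?
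- Can Proposition 4.3 be proved without a zero-free half-plane? This would remove the only use of Fact 2.5.

## References

- [AKS04] M. Agrawal, N. Kayal, N. Saxena. PRIMES is in P. *Ann. of Math.* 160 (2004).
- [Ax67] J. Ax. Solving diophantine problems modulo every prime. *Ann. of Math.* 85 (1967).
- [BLR90] S. Bosch, W. Lütkebohmert, M. Raynaud. *Néron Models.* Springer, 1990.
- [BM67] B. Birch, K. McCann. A criterion for the $p$-adic solubility of diophantine equations. *Quart. J. Math.* 18 (1967).
- [BMS08] M. Blickle, M. Mustață, K. Smith. Discreteness and rationality of $F$-thresholds. *Michigan Math. J.* 57 (2008).
- [Can88] J. Canny. Some algebraic and geometric computations in PSPACE. *STOC* 1988.
- [CDS24] S. Chakrabarti, A. Dwivedi, N. Saxena. Solving polynomial systems over non-fields and applications to modular polynomial factoring. *J. Symbolic Comput.* (2024).
- [CGHN26] Y. Cao, X.-S. Gao, Q.-L. Huang, J. Nie. Irreducibility testing of sparse polynomials over integers is NP-hard and probabilistic polynomial time. arXiv:2610.37179.
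- [Chi22] A. Chistov. An efficient algorithm for testing the solvability for a system of polynomial equations over $p$-adic integers. *St. Petersburg Math. J.* 33 (2022).
- [CK97] A. Chistov, M. Karpinski. Complexity of deciding solvability of polynomial equations over $p$-adic integers. Report 85183, University of Bonn, 1997.
- [CM06] A. Cafure, G. Matera. Improved explicit estimates on the number of solutions of equations over a finite field. *Finite Fields Appl.* 12 (2006).
- [Coh69] P. Cohen. Decision procedures for real and $p$-adic fields. *Comm. Pure Appl. Math.* 22 (1969).
- [CT26] Cureton, Thorner. Report: A quasi-Riemann hypothesis for Dedekind zeta functions. Preprint, hexagon:2610.00200v2, 2026.
- [FS76] M. Fried, G. Sacerdote. Solving diophantine problems over all residue class fields of a number field and all finite fields. *Ann. of Math.* 104 (1976).
- [FSW26] Frei, Sofos, Widmer. Preprint, 2026. Theorem 1.1 is cited as quoted in [CGHN26].
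- [GOS25] A. Garg, R. Oliveira, N. Saxena. Primes via zeros: interactive proofs for testing primality of natural classes of ideals. arXiv, 2025.
- [Gre66] M. Greenberg. Rational points in Henselian discrete valuation rings. *Publ. Math. IHÉS* 31 (1966).
- [GV95] A. Gabrielov, N. Vorobjov. Complexity of stratifications of semi-Pfaffian sets. *Discrete Comput. Geom.* 14 (1995).
- [Hei83] J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. *Theoret. Comput. Sci.* 24 (1983).
- [HW99] M.-D. Huang, Y.-C. Wong. Solvability of systems of polynomial congruences modulo a large prime. *Comput. Complexity* 8 (1999).
- [Kal95] E. Kaltofen. Effective Noether irreducibility forms and applications. *J. Comput. System Sci.* 50 (1995).
- [Kay05] N. Kayal. Solvability of a system of bivariate polynomial equations over a finite field. *ICALP* 2005.
- [Koi96] P. Koiran. Hilbert's Nullstellensatz is in the polynomial hierarchy. *J. Complexity* 12 (1996).
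- [Kol88] J. Kollár. Sharp effective Nullstellensatz. *J. Amer. Math. Soc.* 1 (1988).
- [KPS01] T. Krick, L. M. Pardo, M. Sombra. Sharp estimates for the arithmetic Nullstellensatz. *Duke Math. J.* 109 (2001).
- [Liu26] B. Liu. Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis. arXiv:2610.26835.
- [LO77] J. Lagarias, A. Odlyzko. Effective versions of the Chebotarev density theorem. In *Algebraic Number Fields*, Academic Press, 1977.
- [Ner63] A. Nerode. A decision method for $p$-adic integral zeros of diophantine equations. *Bull. Amer. Math. Soc.* 69 (1963).
- [PY86] C. Papadimitriou, M. Yannakakis. A note on succinct representations of graphs. *Inform. and Control* 71 (1986).
- [VV86] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47 (1986).
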